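\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,microtype}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bn}{\bar\nabla}
\numberwithin{equation}{section}

\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}

\begin{document}

\title[Stable hypersurfaces with spherical boundary]{Stable constant mean curvature hypersurfaces with spherical boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

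\begin{abstract}
We show that a compact, connected, embedded, stable hypersurface of
constant mean curvature in $\R^{n+1}$, $n\geq4$, bounded by a round
$(n-1)$-sphere is a flat ball or a spherical cap. Nothing is assumed about
its topology or its position. The result also holds in the sphere and in
hyperbolic space, and for $n=2,3$ if there is one mirror symmetry.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

J. L. Barbosa and M. do Carmo \cite{BdC} proved that round spheres are the
only closed hypersurfaces of constant mean curvature in $\R^{n+1}$ that are
stable under volume preserving variations, and with J. Eschenburg
\cite{BdCE} they extended this to the other space forms. The simplest
version with boundary concerns a soap bubble on a circular wire: must a
stable hypersurface of constant mean curvature spanning a round sphere of
codimension two be a flat ball or a spherical cap? For surfaces this is
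Problem~2.9 in the survey of R. L\'opez \cite{LopezSurvey}. It is the
question that led D. Maximo and I. Nunes to their recent work \cite{MN}.

Earlier rigidity theorems restrict the topology or the position of the
hypersurface. L. Al\'{\i}as, L\'opez and B. Palmer \cite{ALP} treated
stable two-dimensional disks; see A. Bueno \cite{Bueno} for homogeneous
three-manifolds. Stability was then shown to be unnecessary for disks, by
Maximo--Nunes \cite{MN} and J. M. Espinar \cite{Espinar} in $\R^3$, and by
L\'opez \cite{LopezSpaceForms} in $\mathbb S^3$ and $\mathbb H^3$. In higher
genus there are immersed examples, due to N. Kapouleas \cite{Kapouleas}.
For arbitrary topology, an embedded solution is a cap if it avoids the
exterior of its boundary in the boundary hyperplane, by M. Koiso
\cite{Koiso}, or if it is transverse to that hyperplane along the boundary,
by F. Brito, R. Sa Earp, W. Meeks and H. Rosenberg \cite{BEMR}. An
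immersed solution lying in a ball of radius $1/|H|$ is a cap, by Barbosa
\cite{Barbosa}.

Let $\MM$ be $\R^{n+1}$, $\mathbb S^{n+1}$ or $\mathbb H^{n+1}$, with
$n\geq2$, and let $\Gamma\subset\MM$ be a round $(n-1)$-sphere, that is, a
geodesic sphere of a totally geodesic hypersurface. A \emph{cap} is a
compact region bounded by $\Gamma$ in a totally umbilical hypersurface. In
$\R^{n+1}$ the caps are the flat ball and the small and large spherical
caps. Our hypersurfaces are two-sided, and smooth and immersed up to the
boundary. The \emph{index} is the number of negative Dirichlet eigenvalues
of the Jacobi operator. \emph{Stable} refers to variations that fix the
boundary and preserve volume, so a stable hypersurface has index at most
one. Our main result is the following.

\begin{maintheorem}\label{thm:A}
Let $M\subset\MM$ be a compact connected embedded hypersurface of constant
mean curvature with $\partial M=\Gamma$. Suppose that $M$ is stable or,
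more generally, has index at most one.
\begin{enumerate}
\item[(i)] If $n\geq4$, then $M$ is a cap.
\item[(ii)] If $n=2,3$ and $M$ is invariant under the reflection in one
totally geodesic hypersurface meeting $\Gamma$ orthogonally, then $M$ is a
cap.
\end{enumerate}
\end{maintheorem}

Identify $\Gamma$ with the unit sphere of $\R^n$. Let
$\alpha\colon\Gamma\to\R/2\pi\Z$ be the angle between $M$ and the totally
geodesic ball spanning $\Gamma$, as defined in Section~\ref{sec:prelim}.
For $n\geq3$ it always has a real-valued branch. The flux formula gives
\begin{equation}\label{eq:intro-flux}
\int_\Gamma e^{i\alpha}\,u_a=0,\qquad a=1,\dots,n,
\end{equation}
where $u_1,\dots,u_n$ are the coordinates of $\R^n$.
Theorem~\ref{thm:A}(i) results from two statements about $\alpha$. The
first does not need embeddedness, and the second holds in every dimension.

\begin{maintheorem}\label{thm:B}
Let $n\geq4$, let $M$ be compact and connected, and let
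$x\colon M\to\MM$ be an immersed hypersurface of constant mean curvature
and index at most one, with $x|_{\partial M}$ a diffeomorphism onto
$\Gamma$. Then, after a rotation of $\R^n$, the angle $\alpha$ is a
monotone function of $u_1$. If moreover $\max\alpha-\min\alpha\leq2\pi$,
then $x$ is an embedding onto a cap.
\end{maintheorem}

\begin{maintheorem}\label{thm:C}
Let $n\geq2$, and let $M\subset\MM$ be a compact connected embedded
hypersurface of constant mean curvature and index at most one, with
$\partial M=\Gamma$. Then $\alpha$ has a real-valued branch, and
$\max\alpha-\min\alpha\leq2\pi$.
\end{maintheorem}

In particular, for $n\geq4$ a stable immersed solution is a cap unless its
conormal makes more than a full turn around $\Gamma$.

To prove Theorem~\ref{thm:B} we attach to each unit vector $e\in\R^n$ a map
$F_e\colon M\to e^\perp$. It is built from the Jacobi fields of the
rotations that preserve $\Gamma$ and fix $e$, and it vanishes on
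$\partial M$. The second variations of its components add up to
\[
-\int_M h^2\,(n-4+h^2),
\]
where $h$ is the length of the part of the unit normal that is tangent to
the orbits of these rotations. A degree argument provides an $e$ for which
$F_e$ is orthogonal to the first eigenfunction. For this $e$ we get $h=0$,
so $M$ is axially symmetric, and a count of nodal domains makes $\alpha$
monotone. A nonconstant monotone angle can satisfy \eqref{eq:intro-flux}
only by turning through more than $2\pi$.

For Theorem~\ref{thm:C} we use the pencil of umbilical hypersurfaces
through $\Gamma$. If $M$ is embedded, the angular parameter of the pencil
is a real-valued function on $M$ that extends $\alpha$. Each turn of this
function produces a region on which an explicit function is a positive
subsolution of the Jacobi equation. The index bound leaves room for only
one such region.

\begin{remark}
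We do not settle the problem for surfaces in $\R^3$ in the generality in
which it was posed. For $n=2,3$ the integral above has no sign, and the
mirror symmetry in Theorem~\ref{thm:A}\textup{(ii)} takes its place. For
immersions we do not know whether the bound on the oscillation of $\alpha$
can be dropped. Connectedness is necessary: in $\R^{n+1}$, the disjoint
union of a small cap and a sphere of the same radius has index one.
\end{remark}

\begin{remark}
Several ingredients have precedents. The rotational Jacobi field and
Courant's nodal argument were applied to this problem in \cite{ALP}.
Summing second variations over the conformal gradient fields of a sphere
goes back to H. B. Lawson and J. Simons \cite{LS} and to Y. L. Xin
\cite{Xin}, and balancing test functions by a topological argument to
J. Hersch \cite{Hersch}. A trace of the second variation, centred at a
geometric median, is used by D. Kalaj \cite{Kalaj} for isoperimetric
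regions. In semilinear problems, axial symmetry was derived from Morse
index bounds and a convexity hypothesis by F. Pacella and T. Weth
\cite{PW}. The proof of Theorem~\ref{thm:C} combines a winding angle around
the boundary, as in R. Hardt and L. Simon \cite{HS}, with a statement in
the spirit of the two-piece property of A. Ros \cite{Ros}.
\end{remark}

Section~\ref{sec:prelim} sets up notation and collects the facts we need
about flux and index. Theorems~\ref{thm:B}, \ref{thm:C} and \ref{thm:A} are
proved, in that order, in Sections~\ref{sec:B}, \ref{sec:C}
and~\ref{sec:A}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Rescale the metric $\bar g$ of $\MM$ so that $\Gamma$ is isometric to the
unit sphere $S^{n-1}$. The curvature of $\MM$ is then a constant $c\leq1$.
Let $\sn$ solve $\sn''+c\sn=0$, $\sn(0)=0$, $\sn'(0)=1$, and put
$\cs=\sn'$, so that $\cs^2+c\sn^2=1$. Take polar coordinates
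$(\rho,\theta)$, $\theta\in S^n$, about a centre of $\Gamma$, chosen so
that
\[
\Gamma=\{\rho=R,\ \theta_{n+1}=0\},\qquad \sn R=1,\qquad
\kappa:=\cs R=\sqrt{1-c}.
\]
Define smooth functions on $\MM$ by
\[
(u_1,\dots,u_n,z)=\sn(\rho)\,\theta,\qquad
G=\int_R^\rho\sn(r)\,dr,\qquad V=\cs\rho=\kappa-cG,
\]
and write $u=(u_1,\dots,u_n)$. In $\R^{n+1}$, $(u,z)$ are the Cartesian
coordinates, $G=\frac12(|u|^2+z^2-1)$ and $V=\kappa=1$. With $u_{n+1}=z$
and $1\leq a,b\leq n+1$, we have the standard identities
\begin{equation}\label{eq:basic}
\begin{gathered}
\bn^2u_a=-cu_a\,\bar g,\qquad \bn^2G=V\bar g,\qquad
|\bn G|^2=\sn^2\rho=1+2\kappa G-cG^2,\\
\langle\bn u_a,\bn u_b\rangle=\delta_{ab}-cu_au_b,\qquad
\langle\bn u_a,\bn G\rangle=Vu_a .
\end{gathered}
\end{equation}
From now on the indices $a,b$ range over $1,\dots,n$. We have
$\Gamma=\{z=G=0\}$, and $\bn G,\bn z$ is an orthonormal frame of the normal
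bundle of $\Gamma$. By \eqref{eq:basic},
\begin{equation}\label{eq:radial}
du(X)\in\R\,u\quad\text{for every vector $X$ normal to $\Gamma$.}
\end{equation}

In the rest of the paper $M$ is compact and connected, and
$x\colon M\to\MM$ is an immersed hypersurface of constant mean curvature
that maps $\partial M$ diffeomorphically onto $\Gamma$. We identify
$\partial M$ with $\Gamma$, and use the same letter for a function on $\MM$
and for its composition with $x$. Let $\eta$ be the inward unit conormal.
The angle $\alpha$ and the sign of the unit normal $N$ are fixed by
\begin{equation}\label{eq:alpha}
\eta=-\cos\alpha\,\bn G+\sin\alpha\,\bn z,\qquad
N=-\sin\alpha\,\bn G-\cos\alpha\,\bn z\qquad\text{on }\Gamma.
\end{equation}
We put $A=-\bn N$ and $H=\frac1n\tr A$. For a function $f$ on $\MM$, the
Laplacian of $M$ is then given by
\begin{equation}\label{eq:laplace}
\Delta f=\tr_M\bn^2f+nH\,\partial_Nf .
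\end{equation}
With the convention \eqref{eq:alpha}, the reflection $z\mapsto-z$ changes
the signs of $\alpha$ and $H$. We may therefore assume that $H\geq0$.

\subsection{The pencil of umbilical hypersurfaces}
The function $w=-G+iz$ vanishes exactly on $\Gamma$, and
\eqref{eq:alpha} says that
\begin{equation}\label{eq:dw}
dw(\eta)=e^{i\alpha},\qquad dw(N)=-ie^{i\alpha}.
\end{equation}
For $t\in\R$ let
\[
w_t=\operatorname{Im}(e^{-it}w)=z\cos t+G\sin t .
\]
By \eqref{eq:basic},
\begin{equation}\label{eq:pencil}
\bn^2w_t=(\kappa\sin t-cw_t)\,\bar g,\qquad
|\bn w_t|^2=1+2\kappa\sin t\;w_t-cw_t^2 ,
\end{equation}
and so on $M$
\begin{equation}\label{eq:Deltaw}
\Delta w_t+nc\,w_t=n\,(\kappa\sin t+H\,\partial_Nw_t).
\end{equation}
The zero set $\Sigma_t$ of $w_t$ is a complete totally umbilical
hypersurface containing $\Gamma$. It is a sphere or a hyperplane if $c=0$,
and a hyperplane section of the usual quadric model of $\MM$ otherwise. In
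all cases it is diffeomorphic to $S^n$ or to $\R^n$. The sphere $\Gamma$
divides it into the two connected pieces $\{\arg w=t\}$ and
$\{\arg w=t+\pi\}$, each of which has $\Gamma$ as its boundary.

\subsection{The flux formula}
If $f_1,f_2$ are two of the functions $u_a,z,V$, then
$\bn^2f_j=-cf_j\bar g$, so $f_1\bn f_2-f_2\bn f_1$ is a Killing field. The
next lemma is the balancing formula of \cite{KKS} for these fields.

\begin{lemma}[Flux formula]\label{lem:flux}
We have
\[
\int_\Gamma u_a\cos\alpha=\int_\Gamma u_a\sin\alpha=0,\qquad
\kappa\int_\Gamma\sin\alpha=H\,|\Gamma| .
\]
\end{lemma}

\begin{proof}
Let $D=\{z=0,\ G\leq0\}$. This is the cap with $\alpha=0$, and its normal
is $-\bn z$. By \eqref{eq:alpha}, $M$ and $D$ induce the same orientation
on $\Gamma$. A Killing field $K$ is divergence free and $H_n(\MM)=0$, so
$K$ has the same flux through $M$ and through $D$. Its tangential part
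along $M$ satisfies $\operatorname{div}K^\top=nH\langle K,N\rangle$. Hence
\[
\int_\Gamma\langle K,\eta\rangle=-nH\int_M\langle K,N\rangle
=nH\int_D\langle K,\bn z\rangle .
\]
For $K=V\bn u_a-u_a\bn V$, \eqref{eq:basic} gives
$\langle K,\bn z\rangle=0$ everywhere and
$\langle K,\bn G\rangle=(\kappa^2+c)u_a=u_a$ on $\Gamma$. Thus
$\int_\Gamma u_a\cos\alpha=0$. For $K=u_a\bn z-z\bn u_a$ we get
$\int_\Gamma u_a\sin\alpha=nH\int_Du_a=0$. For $K=V\bn z-z\bn V$ we get
\[
\kappa\int_\Gamma\sin\alpha=nH\int_DV
=nH\,|\Gamma|\int_0^R\cs(r)\sn^{n-1}(r)\,dr=H\,|\Gamma| .\qedhere
\]
\end{proof}

\subsection{The Jacobi operator}
Let
\[
L=\Delta+|A|^2+nc,\qquad
Q(f)=\int_M\bigl(|\nabla f|^2-(|A|^2+nc)f^2\bigr),\quad f\in H^1_0(M).
\]
For a vector-valued function, $Q$ denotes the sum over its components in an
orthonormal basis. Let $\lambda_1<\lambda_2\leq\cdots$ be the Dirichlet
eigenvalues of $-L$, and let $\phi$ be a first eigenfunction. Stability
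means that $Q(f)\geq0$ whenever $\int_Mf=0$, and it implies
$\lambda_2\geq0$. The latter inequality says that the index is at most one.
It gives
\begin{equation}\label{eq:index}
Q(f)\geq0\quad\text{whenever }\int_Mf\phi=0,\qquad
\text{with equality only if }Lf=0 .
\end{equation}

We shall use the unique continuation theorem of N. Aronszajn
\cite{Aronszajn}: on a connected Riemannian manifold, a $C^2$ function that
locally satisfies $|\Delta f|\leq C(|f|+|\nabla f|)$ and vanishes on a
nonempty open set vanishes identically. It leads to the following form of
Courant's argument.

\begin{lemma}\label{lem:courant}
Suppose that the index is at most one. Let $v\in C^\infty(M)$ vanish on
$\partial M$, and let $U_1,U_2$ be disjoint nonempty unions of components
of $\{v\neq0\}$. If $vLv\geq0$ on $U_1\cup U_2$, then $U_1\cup U_2$ is
dense in $M$.
\end{lemma}

\begin{proof}
Let $v_j$ be equal to $v$ on $U_j$ and to zero elsewhere. It is Lipschitz
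and vanishes on $\partial M$, and its gradient is $\nabla v$ on $U_j$ and
zero almost everywhere outside $U_j$. Integration by parts gives
$Q(v_j)=-\int_Mv_jLv\leq0$. Choose a nontrivial combination
$f=a_1v_1+a_2v_2$ orthogonal to $\phi$. Then
$Q(f)=a_1^2Q(v_1)+a_2^2Q(v_2)\leq0$, so $Lf=0$ by \eqref{eq:index}. As $f$
is not identically zero, it cannot vanish on a nonempty open set.
\end{proof}

The rotations of the variable $u$ preserve $\Gamma$. Their generators and
the corresponding Jacobi fields are
\[
K_{ab}=u_a\bn u_b-u_b\bn u_a,\qquad
\psi_{ab}=\langle K_{ab},N\rangle=u_a\,\partial_Nu_b-u_b\,\partial_Nu_a .
\]

\begin{lemma}\label{lem:psi}
We have $L\psi_{ab}=0$ on $M$. On $\Gamma$ we have $\psi_{ab}=0$ and
$\partial_\eta\psi_{ab}=K_{ab}\alpha$.
\end{lemma}

\begin{proof}
The first two claims hold because $K=K_{ab}$ is a Killing field tangent to
$\Gamma$. Since $A$ is self-adjoint, on $\Gamma$ we have
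\[
\partial_\eta\psi_{ab}=\langle\bn_\eta K,N\rangle+\langle\bn_KN,\eta\rangle .
\]
By \eqref{eq:basic} the first term is $(du_a\wedge du_b)(\eta,N)$, which is
zero by \eqref{eq:radial}. Differentiating \eqref{eq:alpha} along $K$ and
using \eqref{eq:basic} gives $\bn_KN=(K\alpha)\,\eta-\kappa\sin\alpha\,K$.
So the second term is $K\alpha$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

\subsection{Axial symmetry}
Fix a unit vector $e\in\R^n$. Let $y,\nu\colon M\to e^\perp$ be the
orthogonal projections of $u$ and of $\partial_Nu$ to $e^\perp$. Define
\begin{equation}\label{eq:F}
F_e=|y|\,\nu-\frac{\langle y,\nu\rangle}{|y|}\,y\quad\text{where }y\neq0,
\qquad F_e=0\quad\text{where }y=0 .
\end{equation}
The matrix $|y|\,\mathrm{Id}-y\otimes y/|y|$ is homogeneous of degree one
in $y$ and smooth away from the origin, so it is a Lipschitz function of
$y$. Hence $F_e$ is Lipschitz on $M$, and it depends continuously on $e$ in
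the uniform norm. It vanishes on $\partial M$ by \eqref{eq:radial}.

\begin{proposition}\label{prop:trace}
On $\{y\neq0\}$ let $h=|F_e|/|y|$. Then
\[
Q(F_e)=-\int_{\{y\neq0\}}h^2\,(n-4+h^2).
\]
\end{proposition}

\begin{proof}
We may take $e=e_1$. Write $F=F_e$, and let
$\Psi=y\wedge\nu\colon M\to\Lambda^2e^\perp$. The components of $\Psi$ are
the functions $\psi_{ab}$ with $2\leq a<b\leq n$, so $Q(\Psi)=0$ by
Lemma~\ref{lem:psi}. We have $|\Psi|=|F|$. Both maps vanish on $\{y=0\}$,
so their derivatives vanish almost everywhere on that set. Therefore
\begin{equation}\label{eq:compare}
Q(F)=Q(F)-Q(\Psi)=-\int_{\{y\neq0\}}\bigl(|d\Psi|^2-|dF|^2\bigr).
\end{equation}

On $\{y\neq0\}$ put $\omega=y/|y|$, so that $\Psi=\omega\wedge F$ and
$\langle\omega,F\rangle=0$. Fix a point, and let subscripts $i=1,\dots,n$
denote derivatives along an orthonormal basis of its tangent space. In
\[
\Psi_i=\omega_i\wedge F+\omega\wedge F_i
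\]
the two terms are orthogonal, because $\omega_i$ and $F$ are both
orthogonal to $\omega$. Using
$\langle\omega,F_i\rangle=-\langle\omega_i,F\rangle$, we obtain
\begin{equation}\label{eq:pointwise}
|\Psi_i|^2-|F_i|^2=|F|^2|\omega_i|^2-2\langle\omega_i,F\rangle^2 .
\end{equation}

Let $\xi\in e^\perp$ be a constant vector orthogonal to $\omega$ at the
chosen point. The function $u_\xi=\langle u,\xi\rangle$ vanishes there, so
$|\bn u_\xi|=|\xi|$ by \eqref{eq:basic}. Also
$\partial_Nu_\xi=\langle\nu,\xi\rangle$, and
$\langle\omega_i,\xi\rangle=(u_\xi)_i/|y|$. Hence
\begin{equation}\label{eq:xi}
\sum_i\langle\omega_i,\xi\rangle^2=\frac{|\xi|^2-\langle\nu,\xi\rangle^2}{|y|^2}.
\end{equation}
These vectors $\xi$ form a space of dimension $n-2$. The projection of
$\nu$ to this space is $F/|y|$, which has length $h$. Summing
\eqref{eq:xi} over an orthonormal basis, and then taking $\xi=F$, gives
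\[
|F|^2\sum_i|\omega_i|^2=h^2(n-2-h^2),\qquad
\sum_i\langle\omega_i,F\rangle^2=h^2-h^4 .
\]
By \eqref{eq:pointwise}, $|d\Psi|^2-|dF|^2=h^2(n-4+h^2)$, and
\eqref{eq:compare} finishes the proof.
\end{proof}

\begin{proposition}\label{prop:axial}
Suppose that $n\geq4$ and that the index is at most one. After a rotation
of $\R^n$,
\begin{equation}\label{eq:S}
\text{$\alpha$ depends only on $u_1$,}\qquad
\text{and}\qquad \psi_{12}=0\ \text{ on }\{u_2=0\}\subset M.
\end{equation}
\end{proposition}

\begin{proof}
The formula
\[
X(e)=\int_M\phi\,F_e\in e^\perp
\]
defines a continuous tangent vector field on $S^{n-1}$, and $X(-e)=X(e)$.
If $X$ had no zero, the map $X/|X|\colon S^{n-1}\to S^{n-1}$ would be
homotopic to the identity through the maps
$e\mapsto e\cos s+(X(e)/|X(e)|)\sin s$, $0\leq s\leq\pi/2$. It would also
factor through the double cover $S^{n-1}\to\R P^{n-1}$, and so have degree
zero modulo $2$. Hence $X$ has a zero, and we rotate it to $e_1$.

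All components of $F_{e_1}$ are now orthogonal to $\phi$, so
$Q(F_{e_1})\geq0$ by \eqref{eq:index}. As $n\geq4$,
Proposition~\ref{prop:trace} forces $h=0$. Thus $y\wedge\nu=0$ on $M$, that
is, $\psi_{ab}=0$ for $a,b\geq2$. By Lemma~\ref{lem:psi},
$K_{ab}\alpha=0$ for $a,b\geq2$. The level sets of $u_1$ in $\Gamma$ are
the orbits of $SO(n-1)$, so $\alpha$ depends only on $u_1$.

For the second claim it is enough to show that $\partial_Nu_2=0$ at every
point $p\in M$ with $u_2(p)=0$. If $y(p)\neq0$, this holds because $\nu(p)$
is a multiple of $y(p)$. If $y(p)=0$, we differentiate $y\wedge\nu=0$ and
get $dy(Y)\wedge\nu(p)=0$ for all $Y\in T_pM$. The vectors
$\bn u_2,\dots,\bn u_n$ are orthonormal at $x(p)$, so $dy$ has rank at
least $n-2\geq2$ on $T_pM$. Hence $\nu(p)=0$.
\end{proof}

\subsection{Monotonicity of the angle}
The remaining steps are valid for every $n\geq2$.

\begin{lemma}\label{lem:sign}
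Suppose that the index is at most one. Let $\psi\in C^\infty(M)$ satisfy
$L\psi=0$ and vanish on $\partial M\cup\{u_2=0\}$. If the function
$\partial_\eta\psi$ on $\Gamma$ is odd in $u_2$, then
$u_2\,\partial_\eta\psi$ does not change sign on $\Gamma$.
\end{lemma}

\begin{proof}
Otherwise, by oddness, the pair $(u_2,\partial_\eta\psi)$ takes all four
combinations of strict signs on $\Gamma$. Then $(u_2,\psi)$ takes all four
near $\partial M$. This gives four disjoint nonempty open subsets of $M$.
Each is a union of components of $\{\psi\neq0\}$, because $\psi$ vanishes
wherever $u_2$ does. The union of two of them is not dense, which
contradicts Lemma~\ref{lem:courant}.
\end{proof}

\begin{proposition}\label{prop:monotone}
Suppose that the index is at most one, that $\alpha$ is real-valued, and
that \eqref{eq:S} holds. Then $\alpha$ is a monotone function of $u_1$. If
$\max\alpha-\min\alpha\leq2\pi$, it is constant.
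\end{proposition}

\begin{proof}
Write $\alpha=f(u_1)$, where $f$ is continuous on $[-1,1]$ and smooth on
$(-1,1)$. By Lemma~\ref{lem:psi},
$\partial_\eta\psi_{12}=K_{12}\alpha=-u_2f'(u_1)$ away from the two poles.
Lemma~\ref{lem:sign} shows that $f'$ does not change sign.

Replacing $u_1$ by $-u_1$ if necessary, assume that $f$ is nondecreasing.
Put $t_0=f(-1)$, $t_1=f(0)$ and
\[
P(t)=2\sin\frac{t-t_0}2\,\sin\frac{t-t_1}2
=\cos\frac{t_1-t_0}2-\cos\Bigl(t-\frac{t_0+t_1}2\Bigr).
\]
This is a linear combination of $1$, $\cos t$ and $\sin t$, so
Lemma~\ref{lem:flux} gives
\[
\int_\Gamma u_1\,P(\alpha)=0 .
\]
Suppose that $\max\alpha-\min\alpha\leq2\pi$. Then
$0\leq\alpha-t_0\leq2\pi$, so $\sin\frac{\alpha-t_0}2\geq0$. Moreover
$|\alpha-t_1|\leq2\pi$ and $u_1(\alpha-t_1)\geq0$, so
$u_1\sin\frac{\alpha-t_1}2\geq0$. The integrand is therefore nonnegative,
and $P(\alpha)=0$ on $\Gamma$. Since the zeros of $P$ are isolated and
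$\Gamma$ is connected, $\alpha$ is constant.
\end{proof}

\subsection{Constant angle}

\begin{lemma}\label{lem:cap}
If $\alpha$ is constant, then $x$ is an embedding onto a cap.
\end{lemma}

\begin{proof}
Let $\alpha\equiv t$. By Lemma~\ref{lem:flux}, $H=\kappa\sin t$. Put
$v=w_t\circ x$ and $b=\partial_Nw_t$. By \eqref{eq:alpha}, $\bn w_t=-N$
along $\Gamma$, so $v=0$, $\nabla v=0$ and $b=-1$ there. By
\eqref{eq:Deltaw} and \eqref{eq:pencil},
\[
\Delta v+ncv=nH(1+b),\qquad 1-b^2=|\nabla v|^2-2Hv+cv^2 .
\]
Where $b<0$ we have $|1+b|\leq|1-b^2|$, and hence
\begin{equation}\label{eq:uc}
|\Delta v|\leq C\,(|v|+|\nabla v|).
\end{equation}
Since $\nabla v$ and $\Delta v$ vanish along $\partial M$, so does
$\nabla^2v$. Attach an exterior collar to $M$, extend the metric smoothly,
and extend $v$ by zero. The extension is $C^2$, so by unique continuation
$v=0$ and $b=-1$ near $\partial M$.

The interior $Z$ of $\{v=0,\ b=-1\}$ in $M$ is thus nonempty and contains
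$\partial M$. Any other point of its closure has a connected neighbourhood
on which $b<0$. There \eqref{eq:uc} and unique continuation give $v=0$, and
then $b=-1$. So $Z$ is closed, $Z=M$, and $x$ is a local isometry into
$\Sigma_t$.

By \eqref{eq:dw}, $x$ maps a collar of $\partial M$ to the side
$\{\arg w=t\}$ of $\Gamma$ in $\Sigma_t$. Glue the closure of the other
side to $M$ along $\Gamma$. We obtain a connected manifold without boundary
and a proper local homeomorphism from it to $\Sigma_t$. This is a covering
map, and it is a homeomorphism because $\Sigma_t$ is simply connected.
Hence $x$ is an embedding onto the closure of $\{\arg w=t\}$.
\end{proof}

\begin{proof}[End of proof of Theorem \textup{\ref{thm:B}}]
Proposition~\ref{prop:axial} gives \eqref{eq:S}. By
Proposition~\ref{prop:monotone}, $\alpha$ is monotone in $u_1$, and it is
constant if its oscillation is at most $2\pi$. In that case
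Lemma~\ref{lem:cap} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

If $H^2+c<0$, then $\cs^2\rho=1-c\sn^2\rho>H^2\sn^2\rho$. By
\eqref{eq:basic} and \eqref{eq:laplace},
$\Delta G\geq n(\cs\rho-H\sn\rho)>0$, so $G\leq0$ on $M$. Thus
$\cos\alpha=-\partial_\eta G\geq0$, and $\alpha$ has a branch with values
in $[-\pi/2,\pi/2]$. For the rest of this section we suppose that
$H^2+c\geq0$.

\subsection{The winding angle}
The following lemma is the only step in this section that uses
embeddedness.

\begin{lemma}\label{lem:angle}
If $M$ is embedded, there is a smooth function $\vartheta\colon M\to\R$
such that $w=|w|e^{i\vartheta}$ on $M$ and $\vartheta|_\Gamma$ is a branch
of $\alpha$. Its minimum $t$ satisfies $\kappa\sin t\geq H$.
\end{lemma}

\begin{proof}
Let $r$ be the distance to $\partial M$ in $M$. By \eqref{eq:dw}, on a
collar we can write $w=r\tilde w$, with $\tilde w$ smooth and
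$\tilde w=e^{i\alpha}$ on $\partial M$. Since $M$ is embedded, $w$ has no
zero in the interior of $M$. So $w/|w|$ extends smoothly to $M$, with
boundary values $e^{i\alpha}$.

The map $(u/|u|,w)$ identifies a neighbourhood of $\Gamma$ in $\MM$ with
the product of $S^{n-1}$ and a small disk in $\C$. Call the circles on
which $u/|u|$ and $|w|$ are constant \emph{meridians}, and orient them by
increasing $\arg w$. The pair $(u/|u|,|w|)$ gives coordinates on a collar
of $\partial M$ in $M$, and the rest of $M$ is at positive distance from
$\Gamma$. Hence every small meridian crosses $M$ exactly once, and
transversally. By \eqref{eq:dw} it crosses towards the side to which $-N$
points. We call this side the positive side of $M$, and use it to define
the intersection number $\gamma\cdot M$ of a path $\gamma$ in
$\MM\setminus\Gamma$ with endpoints off $M$.

By Alexander duality, $H_1(\MM\setminus\Gamma)\cong\Z$ is generated by a
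meridian. It follows that $\int_\gamma d\arg w=2\pi\,(\gamma\cdot M)$ for
every loop $\gamma$ in $\MM\setminus\Gamma$. Fix $q_0\in\MM\setminus M$ and
a value $\Theta_0$ of $\arg w(q_0)$. For $q\in\MM\setminus M$ the number
\[
\Theta(q)=\Theta_0+\int_\gamma d\arg w-2\pi\,(\gamma\cdot M)
\]
is then independent of the path $\gamma$ from $q_0$ to $q$ in
$\MM\setminus\Gamma$. The function $\Theta$ is a smooth branch of $\arg w$
on $\MM\setminus M$. At interior points of $M$ let $\vartheta$ be its limit
from the positive side. Its limit from the other side is $\vartheta+2\pi$.
Since $\vartheta$ is a smooth lift of $w/|w|$ on the interior of $M$, it
extends smoothly to $\partial M$, where it is a branch of $\alpha$.

Let $t=\min_M\vartheta$. We claim that
\begin{equation}\label{eq:Theta}
\Theta\geq t\quad\text{on }\MM\setminus M .
\end{equation}
Given $q\notin M$, move from $q$ inside the connected set
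$\{\arg w=\arg w(q)\}$ to a point close to $\Gamma$. Then go once around a
small meridian in the direction of decreasing $\arg w$. This path meets the
interior of $M$. Up to the first point where it does, $\Theta$ is
nonincreasing along it, and its limit at that point is $\vartheta$ or
$\vartheta+2\pi$. This proves \eqref{eq:Theta}.

Now let $p\in M$ be a point with $\vartheta(p)=t$. On $M$, the function
$w_t=|w|\sin(\vartheta-t)$ vanishes at $p$ and is nonnegative near $p$. We
show that
\begin{equation}\label{eq:touch}
\nabla w_t(p)=0,\qquad \Delta w_t(p)\geq0,\qquad \partial_Nw_t(p)=-1 .
\end{equation}
If $p$ is an interior point, the first two statements hold because $p$ is a
local minimum, and \eqref{eq:pencil} gives $\partial_Nw_t(p)=\pm1$. By
\eqref{eq:Theta}, $w_t=|w|\sin(\Theta-t)\geq0$ near $p$ on the positive
side of $M$. As $-N$ points to that side, the sign is $-1$. If
$p\in\partial M$, then $\alpha(p)=t$, so $\bn w_t(p)=-N(p)$ by
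\eqref{eq:alpha}. This gives the first and third statements. The Hessian of
$w_t|_M$ at $p$ is then nonnegative on inward pointing vectors, and hence
on all vectors. This gives the second statement.

Inserting \eqref{eq:touch} in \eqref{eq:Deltaw} yields
$\kappa\sin t\geq H$.
\end{proof}

\subsection{A subsolution}

\begin{lemma}\label{lem:sub}
If $\kappa\sin t_0=H$, then $v=w_{t_0}|_M$ satisfies $Lv\geq0$ wherever
$v\geq0$.
\end{lemma}

\begin{proof}
Since $H^2+c\geq0$, \eqref{eq:pencil} gives
\[
(\partial_Nw_{t_0})^2\leq1+2Hv-cv^2\leq(1+Hv)^2 .
\]
Recall that $H\geq0$ and $|A|^2\geq nH^2$. Where $v\geq0$, it follows from
\eqref{eq:Deltaw} that
\[
Lv=nH\,(1+\partial_Nw_{t_0})+|A|^2v
\geq nH\,(1+Hv+\partial_Nw_{t_0})\geq0 .\qedhere
\]
\end{proof}

In $\R^{n+1}$ with $H>0$, the set $\{v>0\}$ is the part of $M$ outside a
ball of radius $1/H$ whose boundary contains $\Gamma$.

\begin{proof}[End of proof of Theorem \textup{\ref{thm:C}}]
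Let $\vartheta$ and $t$ be as in Lemma~\ref{lem:angle}. There is a number
$t_0$ such that
\[
\kappa\sin t_0=H,\qquad t_0\leq t<t_0+\pi .
\]
Indeed, if $\kappa\sin t=H$ we take $t_0=t$. Otherwise
$\kappa\sin t>H\geq0>\kappa\sin(t-\pi)$, and the intermediate value theorem
applies. Put $v=w_{t_0}=|w|\sin(\vartheta-t_0)$ on $M$.

Suppose that $\max\vartheta>t_0+2\pi$. The interior of $M$ is connected, so
$\vartheta$ takes on it every value strictly between $t$ and
$\max\vartheta$. Hence the three open sets
\[
W_j=\{p\in M\setminus\partial M:\ j\pi<\vartheta(p)-t_0<(j+1)\pi\},
\qquad j=0,1,2,
\]
are nonempty. They are disjoint, and each is a union of components of
$\{v\neq0\}$. On $W_0\cup W_2$ we have $v>0$, so $vLv\geq0$ there by
Lemma~\ref{lem:sub}. By Lemma~\ref{lem:courant}, $W_0\cup W_2$ is dense in
$M$. This is impossible, since it misses $W_1$.

Therefore $t_0\leq\vartheta\leq t_0+2\pi$ on $M$, and in particular on
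$\Gamma$, where $\vartheta$ is a branch of $\alpha$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

By Theorem~\ref{thm:C}, we may take $\alpha$ to be real-valued, with
oscillation at most $2\pi$. For $n\geq4$, Theorem~\ref{thm:B} then shows
that $M$ is a cap. This proves (i). For (ii) we need a substitute for
Proposition~\ref{prop:axial}.

\begin{lemma}\label{lem:mirror}
Under the hypotheses of Theorem~\textup{\ref{thm:A}(ii)}, condition
\eqref{eq:S} holds after a rotation of $\R^n$.
\end{lemma}

\begin{proof}
After a rotation, the mirror is $\{u_2=0\}$ and the reflection $\sigma$
changes the sign of $u_2$. It preserves $M$, the field $\eta$ and the
function $w$. By \eqref{eq:dw}, $e^{i\alpha}$ is even in $u_2$. So is
$\alpha$, because $\alpha\circ\sigma-\alpha$ is constant and $\sigma$ has a
fixed point on $\Gamma$. By \eqref{eq:alpha}, $d\sigma(N)=N\circ\sigma$
along $\Gamma$, and hence on all of the connected hypersurface $M$. It
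follows that $\psi_{a2}$ is odd under $\sigma$ for $a\neq2$, so it vanishes
on $M\cap\{u_2=0\}$. If $n=2$, this proves \eqref{eq:S}.

Let $n=3$. For $\xi=(\xi_1,0,\xi_3)$ put
\[
K_\xi=\xi_1K_{12}+\xi_3K_{32},\qquad
\psi_\xi=\xi_1\psi_{12}+\xi_3\psi_{32}.
\]
The function $\partial_\eta\psi_\xi=K_\xi\alpha$ is odd in $u_2$. By
Lemma~\ref{lem:sign}, $u_2K_\xi\alpha$ does not change sign on $\Gamma$.
The linear functional $\xi\mapsto\int_\Gamma u_2K_\xi\alpha$ is defined on
a plane, so it vanishes at some unit vector $\xi$. For this vector
$K_\xi\alpha=0$ on $\Gamma$. After a rotation fixing $e_2$ we have
$\xi=e_3$. Then $K_{32}\alpha=0$, so $\alpha$ depends only on $u_1$.
\end{proof}

\begin{proof}[End of proof of Theorem \textup{\ref{thm:A}}]
In case (ii), Lemma~\ref{lem:mirror} and Proposition~\ref{prop:monotone}
show that $\alpha$ is constant. By Lemma~\ref{lem:cap}, $M$ is a cap.
\end{proof}

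\end{document}
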